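# Stokes phenomena and the Chowla conjectures on algebraic differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the series $\sum q^{n^k}$ ($k\ge3$), the series $\sum n^aq^n/(1-q^n)$ ($a=0,2,4,\dots$), and all their derivatives are algebraically independent. This settles two conjectures made by P. Chowla and S. Chowla in 1984, and Zudilin's problem on the algebraic independence of $q$-zeta values. The method also proves Pak's conjecture that the generating functions of $\pi(n)$ and of the $n$-th prime satisfy no algebraic differential equation.

## 1. Introduction

A family of functions or formal series is *differentially independent* if its members and all their derivatives are algebraically independent over $\mathbb C$. A single function that is not differentially independent is *D-algebraic*. For $|q|<1$ put
$$\Theta_k(q)=\sum_{n\ge1}q^{n^k},\qquad \Lambda_a(q)=\sum_{n\ge1}\frac{n^aq^n}{1-q^n}=\sum_{n\ge1}\sigma_a(n)q^n .$$
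By work of Jacobi and Ramanujan, $\Theta_2$ and $\Lambda_1,\Lambda_3,\Lambda_5,\dots$ are D-algebraic.

### The problems and previous results

**The Chowla conjectures.** P. Chowla and S. Chowla [5] conjectured that $\Theta_k$ is not D-algebraic for $k\ge3$, and that $\Lambda_a$ is not D-algebraic for even $a$. The gap theorem of Lipshitz and Rubel [12] needs exponents of superpolynomial growth, so it does not reach any $\Theta_k$. Pak [17, §2.1] lists the case $k=3$ among problems "unapproachable with existing tools". To my knowledge, no case of either conjecture had been proved.

**Zudilin's problem.** The $q$-zeta values are $\zeta_q(s)=\Lambda_{s-1}(q)$. Zudilin [19, Problem 2] asked for a proof that $\zeta_q(2),\zeta_q(4),\zeta_q(6)$ and $\zeta_q(1),\zeta_q(3),\zeta_q(5),\dots$ are algebraically independent over $\mathbb C(q)$. Pupyrev [18] proved linear independence and partial results on algebraic independence; see also Bézivin [4]. Bachmann and Kühn [1, §2.2] record as unproved the version that includes all derivatives of the odd values.

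**Pak's conjecture on primes.** Let $p_n$ be the $n$-th prime. The series $\sum\pi(n)q^n$ and $\sum p_nq^n$ satisfy no *linear* differential equation over $\mathbb C(q)$; see Flajolet, Gerhold and Salvy [8]. Pak [17, §2.1] conjectured that they are not D-algebraic.

### New results

**Theorem 1.** *The functions $\Theta_3,\Theta_4,\Theta_5,\dots,\Lambda_0,\Lambda_2,\Lambda_4,\dots$ and all their derivatives are algebraically independent over the field of all D-algebraic meromorphic functions on the unit disc.*

**Corollary 2.**

1. *Both Chowla conjectures hold.*
2. *The functions $\zeta_q(2),\zeta_q(4),\zeta_q(6)$, together with the odd $q$-zeta values and all derivatives of the latter, are algebraically independent over $\mathbb C(q)$.*
3. *MacMahon's generating function $\prod(1-q^n)^{-n}$ for plane partitions is not D-algebraic.*

*Proof.* In (1), negative even indices are covered by $(q\,d/dq)^a\Lambda_{-a}=\Lambda_a$. In (2), the three even values are D-algebraic, and they are algebraically independent over $\mathbb C(q)$ by Mahler [14]. In (3), $q$ times the logarithmic derivative is $\Lambda_2$. ∎

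**Theorem 3.** *None of $\sum_{p\text{ prime}}q^p$, $\sum\pi(n)q^n$ and $\sum p_nq^n$ is D-algebraic.*

### Method and credit

The starting point is the method of Katsurada and Noda [9, Theorem 3]. They write the remainder of the expansion of an Eisenstein series at $q=1$ as a Mellin–Barnes integral and apply the functional equation inside it. This extracts the exponentially small terms exactly and exhibits a Stokes phenomenon. We do the same for $\Lambda_a$ and $\Theta_k$ in §3. Related transformation formulas appear in [3, 6, 11].

We then show that these exponentially small terms would give too many solutions of the linearization of any algebraic differential equation. For $\Lambda_a$ the solutions come from iterating the Stokes jump (§4), in the spirit of Écalle's alien calculus [7]. For $\Theta_k$ they come from the infinite rank of the exponents $m^{k/(k-1)}$ (§5), in the spirit of Ostrowski's theorem on Dirichlet series [16]. Section 6 proves Theorem 3 and is not needed for Theorem 1.

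## 2. Standard facts

D-algebraic functions form a differential field and are closed under composition. A differentially independent family remains so over any differential field of D-algebraic functions, by additivity of the differential transcendence degree [10, Ch. II]. So it suffices to prove Theorem 1 over $\mathbb C$. We may also substitute $q=e^{-t}$, add D-algebraic functions, and multiply by nonzero ones.

Write $D=d/dt$. Sectors have vertex $0$ and lie on the Riemann surface of $\log t$. Let $\kappa>0$ be rational. Call $f$ a *$\kappa$-sum in direction $\theta$* if, for some integers $M$ and $N\ge1$, the function $g=t^{M/N}f$ is holomorphic on a sector
$$|\arg t-\theta|<\frac{\pi}{2\kappa}+\varepsilon,\qquad |t|<\varepsilon,$$
and satisfies there
$$\Big|g(t)-\sum_{j<J}c_jt^{j/N}\Big|\le C^{J+1}\,\Gamma\Big(1+\frac J{N\kappa}\Big)|t|^{J/N}\qquad(J\ge0).$$
Estimates of this form with $N=\kappa=1$ are called *Gevrey-1*. We write $\hat f$ for the asymptotic expansion of $f$. We use three standard theorems [2, 13, 15].

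**(S1)** Let $\mathcal A_\theta$ be the $\mathbb C$-algebra of germs along the ray $\arg t=\theta$ generated by all sums in direction $\theta$, of all levels $\kappa$. Then $\mathcal A_\theta$ is closed under $D$, and $f\mapsto\hat f$ is an *injective* homomorphism of differential algebras.

For one level this is Watson's theorem. For several levels it is the theorem that multisummation in a fixed direction is a homomorphism of differential algebras extending each $\kappa$-summation, applied in a variable $t^{1/N}$. Several levels are needed only for joint independence, not for Corollary 2.

**(S2)** Let $\delta>0$. Let $h$ be holomorphic and bounded on the union of a disc about $0$ and an infinite sector $\phi_1<\arg\xi<\phi_2$. Then
$$t^{-\delta}\int_0^\infty e^{-\xi/t}\xi^{\delta-1}h(\xi)\,d\xi,$$
taken along rays in this sector, has a Gevrey-1 expansion on closed subsectors of $\phi_1-\pi/2<\arg t<\phi_2+\pi/2$. The expansion is obtained by integrating the Taylor series of $h$ termwise.

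**(S3)** (Ramis–Sibuya.) Let finitely many open sectors cover a punctured disc. Suppose that bounded holomorphic functions on them differ by $O(e^{-c/|t|})$ on the overlaps, with $c>0$. Then they have a common Gevrey-1 expansion, valid on closed subsectors.

## 3. Exact expansions at $q=1$

We use the identities
$$\zeta(-s)=-\frac{(2\pi)^{-s}}{\pi}\sin\frac{\pi s}2\,\Gamma(1+s)\zeta(1+s),\qquad \Gamma(-s)\Gamma(1+s)=-\frac\pi{\sin\pi s}. \tag{1}$$
Rotating the ray in Euler's integral gives
$$|\Gamma(c+iv)|\le\Gamma(c)(\sin\varepsilon)^{-c}e^{-(\pi/2-\varepsilon)|v|}\qquad(c>0,\ 0<\varepsilon<\pi/2). \tag{2}$$
The symbol $\int_{(c)}$ denotes integration upward along $\operatorname{Re}s=c$.

**Proposition 4.** *Let $a\ge0$ be even, and put*
$$E_a(t)=(4\pi^2/t)^{a+1}\sum_{n\ge1}\sigma_a(n)e^{-4\pi^2n/t}.$$
*There are functions $B_a^\pm$ with a common expansion $\hat B_a\in\mathbb C[[t]]$ such that $B_a^\pm$ is a $1$-sum in direction $\pm\theta$ for every $\theta\in(0,\pi/2)$. For $\operatorname{Re}t>0$ they satisfy*
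$$B_a^+-B_a^-=2iE_a,\qquad \Lambda_a(e^{-t})=r_a(t)+c_a(B_a^+-iE_a),$$
*where $r_a\in\mathbb C[1/t,\log t]$ and $c_a\in\mathbb C^\times$.*

*Proof.* Start from
$$\Lambda_a(e^{-t})=\frac1{2\pi i}\int_{(a+2)}\Gamma(s)\zeta(s)\zeta(s-a)t^{-s}\,ds.$$
Move the line to $\operatorname{Re}s=-1/2$, and let $r_a$ be the sum of the residues. Replace $s$ by $-s$ and apply (1). This gives
$$\Lambda_a(e^{-t})=r_a(t)+\frac{c_a}{2\pi i}\int_{(1/2)}\tan\frac{\pi s}2\;Z(s)\Big(\frac t{4\pi^2}\Big)^s ds,$$
where $Z(s)=\Gamma(1+a+s)\zeta(1+s)\zeta(1+a+s)$ and $c_a=-(-1)^{a/2}(2\pi)^{-a-1}$. Define
$$B_a^\pm(t)=\frac1{2\pi i}\int_{(1/2)}\Big(\tan\frac{\pi s}2\pm i\Big)Z(s)\Big(\frac t{4\pi^2}\Big)^s ds.$$
Since $\zeta(1+s)\zeta(1+a+s)=\sum\sigma_a(n)n^{-1-a-s}$, termwise integration gives
$$\frac1{2\pi i}\int_{(1/2)}Z(s)\Big(\frac t{4\pi^2}\Big)^s ds=E_a(t).$$
Both identities follow.

Now $\tan(\pi s/2)\pm i=\pm ie^{\mp\pi is/2}/\cos(\pi s/2)$. By (2), $B_a^\pm$ is therefore holomorphic for $|\arg t\mp\pi/2|<\pi$. Move its line to $\operatorname{Re}s=J+1/2$. The poles crossed are simple, lie at odd integers, and have residues independent of the sign. By (2), the remaining integral is $O(C^JJ!\,|t|^{J+1/2})$, uniformly in $J$, on closed subsectors. This gives the required Gevrey-1 estimates. ∎

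**Proposition 5.** *Let $k\ge3$, $\kappa=1/(k-1)$ and $\beta=1-1/k$. Put*
$$f_k(t)=\Theta_k(e^{-t})-\Gamma(1+1/k)t^{-1/k}+\tfrac12,\qquad X_{\ell,m}=k^{-\kappa}(2\pi m)^{1+\kappa}e^{-\pi i\ell\kappa}t^{-\kappa}.$$
*There are a nonempty finite set $I_k\subset[1-k/2,\,k/2-1]$ and functions $A_k,V_k$ such that*
$$f_k(t)=A_k(t)+\sum_{\ell\in I_k}\sum_{m\ge1}\frac1mV_k(X_{\ell,m})\,e^{-\beta X_{\ell,m}}\qquad(\operatorname{Re}t>0). \tag{3}$$
*The function $V_k(X)$ is holomorphic for $|\arg X|<\pi$. As $X\to\infty$ in closed subsectors, it is asymptotic to a nonzero multiple of $X^{1/2}$. For every $\theta\in(0,\pi/2)$, the functions $A_k$ and $V_k(X_{\ell,m})$ are $\kappa$-sums in direction $\theta$.*

Note that $|\arg X_{\ell,m}|<\pi/2$ when $\operatorname{Re}t>0$.

*Proof.* **Step 1: splitting the integral.** Treat $\Theta_k(e^{-t})=\frac1{2\pi i}\int_{(1)}\Gamma(s)\zeta(ks)t^{-s}ds$ as in Proposition 4. We obtain
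$$f_k(t)=\frac1{2\pi i}\int_{(1/2)}\frac{\sin(\pi ks/2)}{\sin\pi s}\,G(s)\,\zeta(1+ks)\Big(\frac t{(2\pi)^k}\Big)^s ds, \tag{4}$$
where, by Gauss's multiplication formula,
$$G(s)=\frac{\Gamma(1+ks)}{\Gamma(1+s)}=(2\pi)^{(1-k)/2}k^{ks+1/2}\prod_{j=1}^{k-1}\Gamma(s+j/k).$$
Apply the identity
$$\sin\frac{\pi ks}2=2\cos\big(\pi(k/2-1)s\big)\sin\pi s+\sin\frac{\pi(k-4)s}2$$
repeatedly, until $k$ has been reduced to $-1$, $0$, $1$ or $2$. The result is
$$\frac{\sin(\pi ks/2)}{\sin\pi s}=\sum_{\ell\in I_k}e^{\pi i\ell s}+\frac{\epsilon_k}{2\cos(\pi s/2)},\qquad \epsilon_k\in\{0,\pm1\},$$
with $I_k$ as stated.

Let $A_k$ be the contribution of the last term to (4). By (2) it is holomorphic for $|\arg t|<k\pi/2$. Moving its line to $\operatorname{Re}s=J+1/2$ leaves a remainder $O(C^J(J!)^{k-1}|t|^{J+1/2})$ on closed subsectors. Since $\theta+\pi/(2\kappa)<k\pi/2$, the function $A_k$ is a $\kappa$-sum in direction $\theta$.

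Expanding $\zeta(1+ks)$ in the other terms gives
$$f_k-A_k=\sum_{\ell,m}\frac1mW\Big(\frac{e^{\pi i\ell}t}{(2\pi m)^k}\Big),\qquad W(z)=\frac1{2\pi i}\int_{(1/2)}G(s)z^s\,ds.$$
Here $W$ is holomorphic for $|\arg z|<(k-1)\pi/2$, and all its arguments lie in this sector.

**Step 2: a contour integral for $W$.** Let $\mathcal C$ consist of the two rays $\arg x=\pm\pi/k$, oriented upward. For $z>0$ we claim that
$$W(z)=\frac1{2\pi i}\int_{\mathcal C}e^{zx^k-x}\,dx. \tag{5}$$
Multiply the right side by $z^{-s-1}$, where $-1/k<\operatorname{Re}s<0$, and integrate over $z>0$. On $\mathcal C$ we have $x^k=-|x|^k$, and $\cos(\pi/k)>0$, so Fubini's theorem applies. The result is
$$\Gamma(-s)\Gamma(1+ks)\,\frac{e^{-\pi is}-e^{\pi is}}{2\pi i}=G(s).$$
Since $G$ has no poles in $\operatorname{Re}s>-1/k$, Mellin inversion proves (5).

**Step 3: a Laplace integral for $W$.** Put $X=(kz)^{-\kappa}$, $x=Xy$ and $S(y)=y-y^k/k$. Then
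$$W(z)=\frac X{2\pi i}\int_{\mathcal C}e^{-XS(y)}\,dy.$$
Deform $\mathcal C$ to the curve
$$y=re^{i\phi},\qquad r^{k-1}=\frac{k\sin\phi}{\sin k\phi},\qquad|\phi|<\pi/k.$$
On this curve $S$ is real and tends to $+\infty$ at both ends. The only critical point on it is $y=1$, where $S=\beta$. So for $\xi>0$ there is exactly one point $y_\pm(\xi)$ on each half with $S(y_\pm)=\beta+\xi$.

Near $\xi=0$, the functions $y_\pm=1\pm i\sqrt{2\kappa\xi}+\cdots$ are the two determinations of a convergent series in $\sqrt\xi$. Hence
$$\frac{y_+'-y_-'}{2\pi i}=\xi^{-1/2}h(\xi),$$
with $h$ holomorphic at $0$ and $h(0)\ne0$.

The critical values of $S$ are $\beta\omega$ with $\omega^{k-1}=1$, so their real parts are at most $\beta$. Therefore $y_\pm$ and $h$ continue to $\operatorname{Re}\xi>0$. At infinity $y_\pm'=O(|\xi|^{-\beta})$, so $h$ is bounded on closed subsectors. We have shown that
$$W(z)=e^{-\beta X}V_k(X),\qquad V_k(X)=X\int_0^\infty e^{-X\xi}\xi^{-1/2}h(\xi)\,d\xi.$$
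This extends to $|\arg X|<\pi/2$ and proves (3).

By (S2), $X^{-1/2}V_k(X)$ has a Gevrey-1 expansion in $1/X$, with nonzero constant term, on closed subsectors of $|\arg X|<\pi$. Take $\varepsilon<\pi/2-\theta$. If $|\arg t-\theta|<\pi/(2\kappa)+\varepsilon$, then
$$|\arg X_{\ell,m}|\le\frac\pi2+\kappa\Big(\frac{(k-2)\pi}2+\theta+\varepsilon\Big)<\pi.$$
So $V_k(X_{\ell,m})$ is a $\kappa$-sum in direction $\theta$. ∎

## 4. Linearizing a Stokes jump

Fix $b>0$, and put $u=e^{-b/t}$ and $R=\mathbb C[t,1/t]$. Let $\mathcal R$ be the ring generated by $R$ and the functions $\varphi(u)$ and $\varphi(u/t)$, with $\varphi$ holomorphic at $0$. It is closed under $D$. Every $g\in\mathcal R$ has an expansion $\sum g_nu^n\in R[[u]]$, in the sense that
$$g-\sum_{n<N}g_nu^n=O(t^{-M_N}u^N)\qquad(t\to0^+).$$
These expansions respect products and $D$. We regard them as elements of the differential ring $\mathbb C((t))[[u]]$, in which $Du=bt^{-2}u$.

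**Lemma 6.** *Let $y^\pm$ be $d$-tuples of $1$-sums in directions $\theta_\pm\in(-\pi/2,\pi/2)$, with the same expansion $\hat y\in\mathbb C((t))^d$. Let $g\in\mathcal R^d$. Suppose that one of the following holds for small $t>0$, and define $\delta\in\mathbb C((t))[[u]]^d$ accordingly.*

* *(a) $y^-=y^++g$. Put $\delta=g$.*
* *(b) $y^--g=e^{cu/t}(y^+-g)$ with $c\in\mathbb C$. Put $\delta=(cu/t)(\hat y-g)$.*

*If the components of $\hat y$ are differentially dependent, then $\sum_jL_j\delta_j=0$ for some operators $L_1,\dots,L_d\in\mathbb C((t))[D]$, not all zero.*

*Proof.* For integers $m\ge0$ define $\Phi_m(Y)=Y+mg$ in case (a), and $\Phi_m(Y)=g+e^{mcu/t}(Y-g)$ in case (b). Then $\Phi_{m+1}=\Phi_1\circ\Phi_m$ and $y^-=\Phi_1(y^+)$.

Let $\mathfrak a$ be the ideal of differential polynomials over $R$ that vanish at $\hat y$. By (S1), the conditions $P\in\mathfrak a$, $P(y^+)=0$ and $P(y^-)=0$ are equivalent. For $P\in\mathfrak a$, expand
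$$P(\Phi_1(Y))=\sum_{n\ge0}P_n(Y)u^n,$$
where the $P_n$ are differential polynomials over $R$.

We claim that every $P_n$ lies in $\mathfrak a$. Suppose that $P_0,\dots,P_{n-1}$ do. Since $P(\Phi_1(y^+))=P(y^-)=0$, we get $P_n(y^+)=O(t^{-M}u)$ as $t\to0^+$. The positive axis lies inside the sector of $y^+$, so $P_n(\hat y)=0$. This proves the claim.

By induction on $m$, it follows that $P(\Phi_m(\hat y))=0$ in $\mathbb C((t))[[u]]$ for all $P\in\mathfrak a$. Indeed,
$$P(\Phi_{m+1}(\hat y))=\sum_nP_n(\Phi_m(\hat y))\,u^n.$$
The coefficient of each $u^n$ in $P(\Phi_m(\hat y))$ is a polynomial in $m$, so it vanishes identically. The terms linear in $m$ give
$$\sum_jL_j\delta_j=0,\qquad L_j=\sum_s\frac{\partial P}{\partial Y_j^{(s)}}(\hat y)\,D^s.$$
Choose $P\in\mathfrak a\setminus\{0\}$ of least total degree. It has a nonzero partial derivative, and that derivative is not in $\mathfrak a$. So some $L_j$ is nonzero. ∎

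Each $L_j$ preserves $\mathbb C((t))u^n$. The conclusion of Lemma 6 therefore holds for each power of $u$ separately.

**Lemma 7.** *Let $L\in\mathbb C((t))[D]$ be nonzero, let $\lambda,\mu\in\mathbb Z$, and put $v_n=t^{\lambda n+\mu}u^n$. Then $v_n^{-1}Lv_n$ is a nonzero polynomial in $n$ over $\mathbb C((t))$. In particular, $Lv_n=0$ for only finitely many $n$.*

*Proof.* Conjugation by $v_n$ turns $D$ into $D+n(b/t^2+\lambda/t)+\mu/t$. If $L$ has leading term $l_sD^s$, the coefficient of $n^s$ is $l_s(b/t^2+\lambda/t)^s\ne0$. ∎

**Proposition 8.** *The series $\hat B_0,\hat B_2,\hat B_4,\dots$ are differentially independent.*

*Proof.* Suppose that finitely many of them are dependent. Apply Lemma 6(a) with $b=4\pi^2$ and $g=(-2iE_a)_a$, and take the coefficient of $u^n$. By Lemma 7 there are polynomials $T_a$ over $\mathbb C((t))$, not all zero, with
$$\sum_a\sigma_a(n)T_a(n)=0\qquad(n\ge1).$$
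Take $n$ to be a product of two distinct primes. Then the polynomial
$$\sum_a(1+x^a)(1+y^a)T_a(xy)$$
vanishes at every pair of distinct primes, so it is zero.

Let $a$ be the largest index with $T_a\ne0$. Consider the terms in which the exponent of $x$ exceeds that of $y$ by exactly $a$. They add up to $x^aT_a(xy)$ if $a>0$, and to $4T_0(xy)$ if $a=0$. Neither is zero, a contradiction. ∎

## 5. Proof of Theorem 1

Fix finitely many integers $k\ge3$ and finitely many even $a\ge0$. By §2 and Propositions 4 and 5, we must show that the functions $f_k$ and $B_a^+-iE_a$ are differentially independent.

### 5.1. A ring of formal exponential series

Let $\kappa_1>\dots>\kappa_r$ be the number $1$ together with the numbers $1/(k-1)$. Call the functions $4\pi^2n/t$ ($n\ge1$) and the functions $\beta X_{\ell,m}$ of Proposition 5 *basic exponents*. Let $\Omega$ be the additive monoid they generate, including $0$.

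For $Q=\sum_jQ_jt^{-\kappa_j}\in\Omega$ put
$$\nu_j(Q)=\operatorname{Re}(Q_je^{-i\kappa_j\theta}),\qquad \|Q\|=\sum_j\nu_j(Q).$$
On the ray $t=\rho e^{i\theta}$ we have $\operatorname{Re}Q(t)=\sum_j\nu_j(Q)\rho^{-\kappa_j}$. Since $\Omega$ is countable, we can fix $\theta\in(0,\pi/2)$ so that $\nu=(\nu_1,\dots,\nu_r)$ is injective on $\Omega$.

A basic exponent has exactly one nonzero $\nu_j$, and it is positive. Only finitely many basic exponents have $\|Q\|$ below a given bound. Hence each element of $\Omega$ is a sum of two elements in only finitely many ways. Also, each $\nu_j(\Omega)$ is a subset of $[0,\infty)$ with finitely many elements in any bounded interval.

Order $\Omega$ lexicographically by $\nu$. This is a well-ordering compatible with addition. Let $\mathcal T$ be the ring of formal sums
$$\sum_{Q\in\Omega}c_Qe^{-Q},\qquad c_Q\in\mathcal A_\theta,$$
with the derivation $D(ce^{-Q})=(c'-Q'c)e^{-Q}$.

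Call such a series *tame* if there are $M$, $\rho_0\in(0,1]$ and constants $C_Q$ such that
$$|c_Q(\rho e^{i\theta})|\le C_Q\rho^{-M}\quad(0<\rho\le\rho_0),\qquad \sum_QC_Qe^{-\|Q\|}<\infty.$$
Tame series form a ring. They converge absolutely on an initial segment of the ray, and summation is a ring homomorphism.

**Lemma 9.** *A tame series whose sum is zero has all coefficients zero.*

*Proof.* Otherwise, let $Q^0$ be the least exponent with a nonzero coefficient. Choose $\eta>0$ such that, for every $j$, any element of $\nu_j(\Omega)$ exceeding $\nu_j(Q^0)$ exceeds it by at least $\eta$.

Let $Q>Q^0$, and let $h$ be the first index at which $\nu(Q)$ and $\nu(Q^0)$ differ. For small $\rho$, uniformly in $Q$,
$$\sum_j\big(\nu_j(Q)-\nu_j(Q^0)\big)(\rho^{-\kappa_j}-1)\ \ge\ \eta(\rho^{-\kappa_h}-1)-\sum_{j>h}\nu_j(Q^0)\rho^{-\kappa_j}\ \ge\ \frac\eta2\rho^{-\kappa_r}.$$
Since $c_{Q^0}=-\sum_{Q>Q^0}c_Qe^{Q^0-Q}$ on the ray, we get
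$$|c_{Q^0}(\rho e^{i\theta})|\le\rho^{-M}\exp\Big(-\frac\eta2\rho^{-\kappa_r}\Big)\sum_QC_Qe^{\|Q^0\|-\|Q\|}.$$
So $c_{Q^0}$ has zero asymptotic expansion. By (S1) it is zero, a contradiction. ∎

The expansions of §3 define elements $F_k$ and $G_a$ of $\mathcal T$, with sums $f_k$ and $B_a^+-iE_a$. Consider a fixed formal derivative of one of them. Its coefficients are bounded by a polynomial in $1/\rho$ and $m$ (or $n$); for $F_k$ this follows from Cauchy's estimate applied to $V_k$. The corresponding $\|Q\|$ grow at least linearly in $m$ (or $n$). So these derivatives are tame. Their sums are the derivatives of the functions, because the expansions converge locally uniformly for $\operatorname{Re}t>0$.

By Lemma 9, every differential relation over $\mathbb C$ among our functions therefore holds in $\mathcal T$ for the family $\mathbf F=(F_k,G_a)$.

### 5.2. There is no formal relation

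Suppose that $P(\mathbf F)=0$, where $P$ is a nonzero differential polynomial over $\mathbb C$ of least total degree.

If $P$ involves only the variables belonging to the $G_a$, take the coefficient of $e^{-0}$. This gives a relation among the $B_a^+$, hence among the $\hat B_a$, contrary to Proposition 8.

So $P$ involves the variable $Y$ belonging to some $F_k$, or one of its derivatives. By minimality,
$$L=\sum_s\frac{\partial P}{\partial Y^{(s)}}(\mathbf F)\,D^s\in\mathcal T[D]$$
is nonzero. We prove two contradictory claims about its kernel. The *leading exponent* of a nonzero series is the least $Q$ with $c_Q\ne0$.

**Claim 1. The nonzero solutions of $LU=0$ in $\mathcal T$ have only finitely many leading exponents.**

Write $L=\sum_Qe^{-Q}L_Q$ with $L_Q\in\mathcal A_\theta[D]$. Let $Q^*$ be least with $L_{Q^*}\ne0$. Suppose that $LU=0$ and that $U$ has leading term $ce^{-Q}$. The term of $LU$ with exponent $Q^*+Q$ shows that $L_{Q^*}(ce^{-Q})=0$.

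This is an ordinary linear differential equation for the holomorphic function $ce^{-Q}$. By Lemma 9, such functions with distinct $Q$ are linearly independent over $\mathbb C$. So the number of possible $Q$ is at most the order of $L_{Q^*}$.

**Claim 2. They have infinitely many leading exponents.**

Let $j$ be the index with $\kappa_j=1/(k-1)$. For a $\mathbb Q$-linear map $\chi:\mathbb C\to\mathbb Q$, define
$$\partial_\chi\sum_Qc_Qe^{-Q}=\sum_Q\chi(Q_j)\,c_Qe^{-Q}.$$
This is a $\mathbb C$-linear derivation of $\mathcal T$ that commutes with $D$. It kills every member of $\mathbf F$ other than $F_k$, since their exponents have $Q_j=0$. Applying it to $P(\mathbf F)=0$ gives
$$L(\partial_\chi F_k)=0.$$

For fixed $\ell$ and a prime $p$, the exponent $\beta X_{\ell,p}$ of $F_k$ has $Q_j$ equal to a fixed nonzero constant times $p\cdot p^{1/(k-1)}$. The numbers $p^{1/(k-1)}$ span an infinite-dimensional $\mathbb Q$-vector space. Otherwise they would all lie in one number field, and since $k-1\ge2$, every prime would ramify in it.

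List the nonzero exponents of $F_k$ in increasing order as $Q^{(1)}<Q^{(2)}<\cdots$. Their coefficients $m^{-1}V_k(X_{\ell,m})$ are nonzero. For infinitely many $n$, the number $Q_j^{(n)}$ is not in the $\mathbb Q$-span of $Q_j^{(1)},\dots,Q_j^{(n-1)}$. For such an $n$, choose $\chi$ to vanish on that span and to equal $1$ at $Q_j^{(n)}$. Then $\partial_\chi F_k$ is a solution with leading exponent $Q^{(n)}$.

The two claims contradict each other, and Theorem 1 follows. ∎

The classical exceptions are visible in the proof. For $k=2$ the exponents are proportional to $m^2$ and span a space of dimension one. For odd $a$ the factor $\tan(\pi s/2)$ in Proposition 4 is replaced by a constant, so there is no Stokes jump.

## 6. Proof of Theorem 3

In this section $w=1/t$ and $u=e^{-w}$, so $b=1$. Let $\Sigma$ be the half-strip $|\operatorname{Im}w|<1/2$, $\operatorname{Re}w>w_0$, with $w_0$ large.

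Suppose that a holomorphic function on $\Sigma$ has an asymptotic expansion in powers of $1/w$. By Cauchy's estimate, its derivatives have the differentiated expansions on the real axis. So if the function is D-algebraic, its expansion is too.

We use the prime number theorem in the form $\pi(x)=\operatorname{li}x+O_A(x(\log x)^{-A})$ for every $A$.

### 6.1. The series $\sum q^p$ and $\sum\pi(n)q^n$

Define
$$y^\pm(t)=\int_0^{\infty e^{\pm\pi i/4}}e^{-\xi/t}\,\Gamma(1-\xi)\,d\xi.$$
The function $\Gamma(1-\xi)$ is bounded on small sectors about these two rays. By (S2), $y^\pm$ are $1$-sums in directions $\pm\pi/4$ with a common expansion $\hat y$. Joining the rays by vertical segments at half-integers and taking residues gives
$$y^-=y^++2\pi i\sum_{n\ge1}\frac{(-1)^nu^n}{(n-1)!}.$$
If $\hat y$ were D-algebraic, Lemma 6(a) would give a nonzero operator killing every $u^n$ with $n\ge1$. Lemma 7 excludes this.

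Put $\tau=e^{-w}$ with $w\in\Sigma$, so that $|\arg\tau|<1/2$. By Euler's integral,
$$\int_0^{1/2}e^{-w\xi}\,\Gamma(1-\xi)\,d\xi=\tau\int_0^\infty e^{-\tau x}\,\frac{1-x^{-1/2}}{\log x}\,dx.$$
The left side has expansion $\hat y$, by Watson's lemma on Laplace integrals. The primitive of $(1-x^{-1/2})/\log x$ vanishing at $0$ differs from $\pi(x)$ by $O_A(1+x(\log(x+2))^{-A})$. Integrating by parts, the right side therefore equals
$$\tau\sum_pe^{-p\tau}+O_A(|w|^{-A}).$$
Thus $\tau\sum_pe^{-p\tau}$ has expansion $\hat y$ on $\Sigma$, and $\sum_pq^p$ is not D-algebraic. Neither is $\sum\pi(n)q^n=(1-q)^{-1}\sum_pq^p$.

### 6.2. The series $\sum p_nq^n$

Now put $\tau=we^{-w}=u/t$, so that $|\arg\tau|<1$ on $\Sigma$. Define
$$H_0(\tau)=\int_0^1e^{-\tau\operatorname{li}x}\,dx,\qquad H_1(\tau)=\int_1^\infty e^{-\tau\operatorname{li}x}\,dx.$$
We have $\operatorname{li}x=\log|x-1|+O(1)$ near $x=1$, and $\operatorname{li}x<0$ on $(0,1)$. Hence $H_1$ converges for $0<\operatorname{Re}\tau<1$, and
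$$H_0(\tau)=\sum_{n\ge0}h_n\tau^n\quad(|\tau|<1),\qquad\text{with all } h_n>0.$$

**Lemma 10.** *The functions $K^\pm=u\big(H_0(\tau)+e^{\pm\pi i\tau}H_1(\tau)\big)$ continue from $\Sigma$ to $1$-sums in the variable $t$, in directions $\mp5\pi/16$, with a common expansion $\hat K\in\mathbb C[[t]]$.*

*Proof.* We apply (S3) to three sectors at $w=\infty$. Let $\mathcal E(z)=\int_{-\infty}^ze^s\,ds/s$, continued from $\arg z=\pi$ to $-\pi/2<\arg z<3\pi/2$. This is the exponential integral. It equals $\operatorname{li}e^z$ for $z<0$ and $\operatorname{li}e^z-\pi i$ for $z>0$. On closed subsectors it satisfies $\mathcal E(z)=e^zz^{-1}(1+O(1/z))$ as $z\to\infty$. Put
$$\Psi(w,v)=\exp\big(v-\tau\mathcal E(w+v)\big)=\exp\Big(v-\frac{we^v}{w+v}\big(1+O(|w+v|^{-1})\big)\Big).$$

*The two large sectors.* Let $w$ be large, with $-\pi/4<\arg w<7\pi/8$. Integrate $\Psi\,dv$ from infinity to $0$ along the ray $\arg v=5\pi/8$, and then along
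$$v(r)=r+\log(1+r/w),\qquad r\ge0.$$
On the ray, the angle between $v$ and $w$ is at most $7\pi/8$. So $|w+v|\ge c(|w|+|v|)$, and
$$|\Psi|\le Ce^{\operatorname{Re}v}. \tag{6}$$
On the second part, $we^v/(w+v)=e^r(w+r)/(w+v)=e^r(1+o(1))$, uniformly in $r$ as $w\to\infty$. Also $v'(r)$ is bounded. So
$$|\Psi\,v'(r)|\le C(1+|r|)\,|e^r|\exp(-|e^r|/2). \tag{7}$$
This bound also holds for complex $r$ with $\operatorname{Re}r\ge0$ and $|\operatorname{Im}r|\le\pi/6$. By (6) and (7), the integral is holomorphic and bounded in $w$.

For real $w$, deform the path of $z=w+v$ through the upper half-plane onto the real axis. The singularity at $z=0$ is $O(|z|^{-\tau})$ and is integrable. The substitution $x=e^z$ shows that the integral equals $K^+$.

Thus $K^+$ continues boundedly to this sector. By complex conjugation, $K^-$ continues boundedly to $-7\pi/8<\arg w<\pi/4$. On the overlap $|\arg w|<\pi/4$, analytic continuation gives
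$$K^--uH_0(\tau)=e^{-2\pi i\tau}\big(K^+-uH_0(\tau)\big). \tag{8}$$
Hence $K^+-K^-=O(|\tau|)=O(e^{-c|w|})$ there.

*The third sector.* For $5\pi/6<\arg w<7\pi/6$, define $K^0$ by integrating $\Psi\,dv$ along the segment from $v=w$ to $0$, and then along $v(r)$ as $r$ runs over the segment from $0$ to $\log(-w)$. The bounds (6) and (7) hold on these two pieces for the same reasons as before. So $K^0$ is holomorphic and bounded.

Let $5\pi/6<\arg w<7\pi/8$. By Cauchy's theorem, $K^+-K^0$ consists of integrals over the two paths
$$v=w+se^{5\pi i/8}\qquad\text{and}\qquad v=v\big(\log(-w)+s\big),\qquad s\ge0.$$
On the first path, (6) holds and $\operatorname{Re}v\le-c(|w|+s)$. On the second, (7) holds and $|e^r|=|w|e^s$. So $K^+-K^0=O(e^{-c|w|})$. By conjugation, the same holds for $K^--K^0$ on their overlap.

Now (S3) gives a common Gevrey-1 expansion. The sectors of $K^\pm$ have opening $9\pi/8>\pi$ and bisectors $\arg t=\mp5\pi/16$. ∎

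Equation (8) is case (b) of Lemma 6, with $g=uH_0(u/t)$ and $c=-2\pi i$. For $n\ge2$, the term of $\delta$ containing $u^n$ is
$$2\pi i\,h_{n-2}\,t^{1-n}u^n\ne0.$$
By Lemma 7, no nonzero operator kills all these terms. So $\hat K$ is not D-algebraic.

It remains to connect $\hat K$ with the primes. Since $\pi(x)=n-1$ on $[p_{n-1},p_n)$, where $p_0=0$, we have
$$(e^\tau-1)\sum_{n\ge1}p_ne^{-n\tau}=\int_0^\infty e^{-\tau\pi(x)}\,dx.$$
For $x\ge3$ and $w\in\Sigma$, the prime number theorem gives
$$\big|e^{-\tau\pi(x)}-e^{-\tau\operatorname{li}x}\big|\le C_A|\tau|\,x(\log x)^{-A}\exp(-c|\tau|x/\log x).$$
Taking $x/\log x$ as a new variable shows that the integral of this bound is $O_A(|\tau|^{-1}|w|^{2-A})$. The range $0<x<3$ contributes $O(1)$. Moreover $u=\tau/w$, and $u(H_0+H_1)=K^++O(|\tau|)$ because $K^+$ is bounded. Therefore
$$u(e^\tau-1)\sum_{n\ge1}p_ne^{-n\tau}=K^++O_A(|w|^{1-A})\qquad(w\in\Sigma)$$
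for every $A$.

The left side thus has expansion $\hat K$, so it is not D-algebraic. It would be D-algebraic if $\sum p_nq^n$ were. This proves Theorem 3. ∎
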